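# Wave propagation in quasiperiodic waveguides – Modes, radiation condition and limiting absorption principle at almost every frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Helmholtz equation in a waveguide of any dimension whose coefficients are, up to a local perturbation, analytic and quasiperiodic of order 2. In a periodic waveguide, Floquet theory provides finitely many propagative modes, and these define the radiation condition. We prove that the same picture holds in the quasiperiodic case at almost every frequency, for every non-Liouville ratio of periods, with no smallness, genericity or hyperbolicity assumption. The bounded solutions form a space of finite dimension $2r$, equal to the multiplicity of the absolutely continuous spectrum. This space splits into $r$ rightgoing and $r$ leftgoing modes, which are analytic in the phase and are transported from cell to cell by unitary matrices. The limiting absorption solution is the only solution made of outgoing modes and an exponentially decaying term. For Schrödinger operators on a strip, the proof extends the Avila–Krikorian dichotomy to the case where zero and nonzero Lyapunov exponents coexist.

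## 1. Presentation

### 1.1. The model problem and the assumptions on the coefficients

Let $S$ be a bounded Lipschitz domain of any dimension. Let $\Omega=\mathbb R\times S$, with points $(x,x')$ and cells $\mathcal C_n=(n,n+1)\times S$. We consider

$$-\operatorname{div}(\mu\nabla u_\varepsilon)-\rho\,(\omega^2+i\varepsilon)\,u_\varepsilon=f\quad\text{in }\Omega,\tag{$\mathscr P_\varepsilon$}$$

with Dirichlet or Neumann boundary conditions, under the following assumptions.

- The real symmetric matrix field $\mu$ and the function $\rho$ are measurable, with positive upper and lower bounds. The source $f\in L^2(\Omega)$ has bounded support.
- Outside a bounded set, $(\mu,\rho)$ coincides, for some phase $s\in\mathbb T=\mathbb R/\mathbb Z$, with
$$\mu_s(x,x')=\mu_p(s+\delta x,x,x'),\qquad \rho_s(x,x')=\rho_p(s+\delta x,x,x').$$
The functions $\mu_p,\rho_p$ obey the same bounds and are 1-periodic in their first two variables. They are real-analytic in the first variable, with values in $L^\infty(\mathbb T\times S)$.
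- The ratio $\delta$ is irrational, and
$$\operatorname{dist}(j\delta,\mathbb Z)\ge e^{-o(j)}\qquad(j\to+\infty).\tag{1.1}$$
Every irrational that is not a Liouville number satisfies (1.1).

For $\varepsilon>0$ the problem is well posed in $H^1(\Omega)$. We want to characterize the limit of $u_\varepsilon$ by its behaviour at infinity.

### 1.2. Theoretical difficulties and earlier work

In periodic waveguides, the limit is characterized by a radiation condition built on Floquet modes [12, 19]. Amenoagbadji, Fliss and Joly [1] carried this programme over to one-dimensional quasiperiodic media. Their results hold at *regular* frequencies, which are defined by two implicit assumptions: an eigenpair of a propagation operator converges as $\varepsilon\to0$, and its limit has nonzero flux. They ask which frequencies of the absolutely continuous spectrum have these properties.

The mere existence of $\lim u_\varepsilon$ for almost every $\omega$ is an abstract fact [26, §6.1]. The difficulty lies in the modes. In dimension one there is a single channel, and the theory of $SL(2,\mathbb R)$ cocycles applies. After Eliasson's perturbative theorem [10], Avila and Krikorian [5] and Avila, Fayad and Krikorian [3] proved a dichotomy: at almost every energy, either the Lyapunov exponent is positive or the cocycle is analytically conjugate to rotations.

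In a waveguide, propagative channels coexist with infinitely many evanescent ones. The latter may carry localized states at a dense set of frequencies, and then no uniform separation between the two kinds of channels exists. Even with finitely many channels, the theory of Kotani and Simon [21] only gives modes that are measurable in $s$.

Much is known when a uniform separation (partial hyperbolicity) is available; see [15, 17, 22, 25]. The closest result is due to Ge and Jitomirskaya [16]. For Aubry duals of scalar operators with positive Lyapunov exponent and Diophantine ratio, they reduce the centre cocycle to a constant outside a set of energies of Hausdorff dimension zero. There the separation comes from the special form of the operator. Almost reducibility of matrix cocycles is studied in [27]. We know of no construction of regular modes without such a separation, for waveguides or for strips.

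### 1.3. Main results

The energy flux of $u$ is $Q(u)=\operatorname{Im}\int_{\mathcal C_n}\bar u\,(\mu\nabla u)\cdot e_x$. It is independent of $n$ when $u$ solves the homogeneous equation with $\varepsilon=0$.

**Theorem 1.1.** *For almost every $\omega>0$ there are an integer $r\ge0$, a number $\gamma>0$, and rows $u^\pm(s)=(u^\pm_1(s),\dots,u^\pm_r(s))$ of solutions of*
$$-\operatorname{div}(\mu_s\nabla u)=\rho_s\,\omega^2u\tag{1.2}$$
*with the following property.*

*(i) The maps $s\in\mathbb T\mapsto u^\pm(s)\in H^1(\mathcal C_0)^r$ are analytic, and there are analytic maps $U^\pm:\mathbb T\to U(r)$ such that*
$$u^\pm(s;x+1,x')=u^\pm(s+\delta;x,x')\,U^\pm(s).$$
*In the basis $(u^+,u^-)$, the Hermitian form $Q$ has matrix $\operatorname{diag}(I_r,-I_r)$.*

*Moreover, fix any phase $s$ and any local perturbation $(\mu,\rho)$ of $(\mu_s,\rho_s)$. Then the following holds for almost every $\omega$.*

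*(ii) Every solution of (1.2) with $\|u\|_{L^2(\mathcal C_n)}\le e^{o(|n|)}$ is a combination of the $u_j^\pm(s)$. The absolutely continuous spectrum of $-\rho_s^{-1}\operatorname{div}\mu_s\nabla$ has multiplicity $2r$ at $\omega^2$.*

*(iii) For every $f$, $u_\varepsilon$ converges in $H^1_{loc}$ as $\varepsilon\downarrow0$. Its limit is the unique solution $u$ of $(\mathscr P_0)$ for which there are $a^\pm\in\mathbb C^r$ with*
$$\|u-u^\pm(s)\,a^\pm\|_{H^1(\mathcal C_n)}=O(e^{-\gamma|n|})\qquad(n\to\pm\infty).\tag{1.3}$$

We deduce this from an abstract statement, Theorem 2.1, which also covers matrix-valued and long-range lattice operators. It has the following consequence.

**Corollary 1.2.** *Let $\mathcal V$ be an analytic Hermitian matrix function on $\mathbb T$, and let $\delta$ satisfy (1.1). Consider the equation $u_{n+1}+u_{n-1}+\mathcal V(s+n\delta)u_n=Eu_n$. For almost every $E$, the Oseledets space of exponent zero of the transfer cocycle agrees almost everywhere with an analytic subbundle. On this subbundle the cocycle is analytically conjugate to a unitary cocycle.*

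**Remark 1.3.** The matrices $U^\pm$ cannot be made constant in general. Let $S$ be the unit ball of $\mathbb R^3$, and let $O(x)\in SO(3)$ solve $O'=a(\delta x,x)O$ with $a$ analytic on $\mathbb T^2$. The change of variables $x'\mapsto O(x)x'$ turns the Laplacian into an operator of the above type, with modes $e^{i\xi x}\phi(O(x)^{-1}x')$. If these were spanned by Bloch waves, then $O$ would be quasiperiodic. This fails for the ergodic systems of [11].

### 1.4. Method and outline

In Section 2 we lift the problem to $\mathbb Z^2$, one coordinate being the cell number and the other the Fourier index of the phase. Exponential weights in $x$ and complex shifts of $s$ then become a single operation. Complexifying the phase to obtain an integer invariant is an idea of Avila [2]; see also [4].

The key step is in Section 3. At almost every energy, the operator becomes invertible under small weights in all but finitely many directions, and *all these inverses have the same real part*. In Section 4, this identity lets us continue their differences across real phases, which produces the analytic space of modes. In Section 5 we remove the absorption. Propositions 5.2 and 5.3 prove the counterparts of the two assumptions of [1]. Two estimates are deferred to the appendices, and (1.1) is used only in Appendix A.

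**Notation used throughout the paper.**

1. Inner products are linear in the first argument, $\operatorname{Re}a=(a+a^*)/2$, and $\langle n\rangle=1+|n|$.
2. $\mathbb T_y=\{s\in\mathbb C/\mathbb Z:2\pi|\operatorname{Im}s|\le y\}$ and $\square_L=\mathbb Z^2\cap[-L/2,L/2)^2$.
3. $p/q$ denotes a continued fraction convergent of $\delta$, and $\operatorname{sgn}0=1$.
4. The constants $C,c>0$ may depend on the operator and on the energy, but never on $\varepsilon$.

## 2. Lifting to the lattice $\mathbb Z^2$

### 2.1. Covariant operators and an abstract form of the result

Let $\mathcal H$ be a separable Hilbert space. Consider a 1-periodic family of matrices $a(s)=(a(s)_{n,n'})_{n,n'\in\mathbb Z}$ with entries in $\mathcal L(\mathcal H)$. It is *covariant* if $a(s)_{n+1,n'+1}=a(s+\delta)_{n,n'}$. We identify it with a formal series $a=\sum_{m\in\mathbb Z^2}\hat a(m)W_m$ through

$$a(s)_{n,n'}=\sum_k\hat a(k,n-n')\,e^{2\pi ik(s+(n+n')\delta/2)}.\tag{2.1}$$

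Products and adjoints follow the rules $W_mW_{m'}=e^{i\pi\delta\,m\wedge m'}W_{m+m'}$ and $W_m^*=W_{-m}$. This is the usual noncommutative torus; see [6].

Let $\mathcal A$ be the algebra of series with exponentially decaying coefficients. It acts on $\ell^2(\mathbb Z^2,\mathcal H)$ by left multiplication, and a Fourier transform in $k$ identifies this action with $\int^\oplus a(s)\,ds$. The multiplication rules are invariant under $SL(2,\mathbb Z)$. Hence each oriented basis of $\mathbb Z^2$ gives its own realization (2.1) of the same series. We call the initial basis *physical*.

We fix $H=H^*\in\mathcal A$ such that, in some Schatten class of integer order $\nu$,

$$\|\hat H(m)\|_{\mathfrak S_\nu}\le Ce^{-h|m|}.\tag{2.2}$$

We write $K=H-E$ and $G(E)=K^{-1}$. With $\chi=1_{n\ge0}$, the *flux form* is $F(u,u')=\langle i[H(s),\chi]u,u'\rangle$.

**Theorem 2.1.** *Assume (1.1) and (2.2). For almost every real $E$ there are $\gamma>0$ and rows $\varphi^\pm(s)$, consisting of $r_\pm<\infty$ solutions of $H(s)\varphi=E\varphi$, such that*
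$$\varphi^\pm(s;n+1)=\varphi^\pm(s+\delta;n)\,U^\pm(s).$$
*Here $\varphi^\pm(\cdot\,;0)$ and $U^\pm:\mathbb T\to U(r_\pm)$ are analytic, and $F$ has matrix $\operatorname{diag}(I,-I)$ in the basis $(\varphi^+,\varphi^-)$.*

*For each $s$, the following holds for almost every $E$. The entries of $G(E+i\varepsilon,s)$ converge in norm as $\varepsilon\downarrow0$. For every $\eta>0$ they are $O(e^{\eta(|n|+|n'|)})$, uniformly for small $\varepsilon$. The limit satisfies*
$$G(E+i0,s)_{n,n'}=i\,\varphi^\pm(s;n)\,\varphi^\pm(s;n')^*+O\big(e^{C\sqrt{|n'|}-\gamma|n-n'|}\big),\qquad\pm(n-n')\ge0.\tag{2.3}$$
*The $\varphi_j^\pm(s)$ form a basis of the subexponential solutions, and $r_++r_-$ is the multiplicity of the absolutely continuous spectrum of $H(s)$ at $E$.*

### 2.2. Vectors supported in a square

Let $\mathcal M$ be the von Neumann algebra of operators on $\ell^2(\mathbb Z^2,\mathcal H)$ that commute with right multiplication by the $W_m$. Its elements are series. It carries the semifinite trace $\tau(a)=\operatorname{tr}\hat a(0)$, and we put $\|a\|_2^2=\tau(a^*a)=\sum\|\hat a(m)\|_{HS}^2$.

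A *basis vector* is a vector $1_m\otimes e$, with $e$ in a fixed orthonormal basis of $\mathcal H$. Such a vector $\phi$ satisfies $\|a\phi\|\le\|a\|_2$. Since $\tau(H^{2\nu})<\infty$, the spectral projections of $H$ away from $0$ have finite trace. We put $\lambda(a)=\inf_{\|\psi\|=1}\|a\psi\|$.

**Lemma 2.2.** *Let $a\in\mathcal A$. The infimum of $\|a\psi\|$ over unit vectors supported in $\square_L$ is at most $\lambda(a)+CL^{-1}\sum|m|\,\|\hat a(m)\|$, with $C$ absolute. For fixed coefficients, $\lambda(a)$ is continuous in $\delta$. If $a$ is a scalar plus a series with compact coefficients, then $a$ is invertible if and only if $\lambda(a)>0$.*

*Proof.* Take $\theta\in C_c^\infty((0,1)^2)$ with $\|\theta\|_{L^2}=1$. For $\|\psi\|=1$ and $b\in\mathbb R^2$, put $\psi_b(m)=\theta(m/L-b)\psi(m)$. Then $\int\|\psi_b\|^2db=1$, and Minkowski's inequality gives
$$\Big(\int\|a\psi_b\|^2db\Big)^{1/2}\le\|a\psi\|+\sum_m\|\hat a(m)\|\,\|\theta(\cdot-m/L)-\theta\|_{L^2}.$$
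A right multiplication moves the support of $\psi_b$ into $\square_L$. This proves the first claim. The infimum over $\square_L$ is continuous in $\delta$, so $\lambda(a)$ is a uniform limit of continuous functions.

When $\delta$ is replaced by $p/q$, the Floquet–Bloch transform represents $a$ by the operators $a_q(i\phi)$, $\phi\in\mathbb R^2$, where
$$a_q(\zeta)=\sum_me^{\zeta\cdot m}\,w_m\otimes\hat a(m)\quad\text{on }\mathbb C^q\otimes\mathcal H.$$
Here the $w_m$ are the unitary clock and shift matrices obeying the same rules as the $W_m$. In the last case of the lemma these operators are scalar plus compact, so $\lambda(a)=\lambda(a^*)$. By continuity this equality also holds for $\delta$. ∎

**Lemma 2.3.** *If $\psi$ is supported in $\square_q$ and $a\in\mathcal M$, then $\|a\psi\|\le4\sqrt q\,\|a\|_2\|\psi\|$.*

*Proof.* View $\psi$ as the series with rank one coefficients $\psi(m)\otimes e^*$, for a fixed unit vector $e$. Then $\|a\psi\|\le\|a\|_2\sup_s\|\psi(s)\|$. Any $q$ consecutive points $n\delta$ are $1/(2q)$-separated modulo 1. The large sieve inequality [23], applied to each diagonal of $\psi(s)$, shows that $q$ consecutive columns have squared Hilbert–Schmidt norm at most $3q\|\psi\|^2$. Non-adjacent blocks of $q$ columns occupy disjoint rows. Hence $\|\psi(s)\|\le2\sqrt{3q}\,\|\psi\|$. ∎

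### 2.3. Exponential weights

For $z=(y,g)\in\mathbb R^2$, let $a^z=\sum e^{z\cdot m}\hat a(m)W_m$. This operation is multiplicative, and
$$a^z(s)=e^{gn}\,a(s-iy/2\pi)\,e^{-gn},\qquad(a^z)^*=(a^*)^{-z}.$$
By the Combes–Thomas argument, an element of $\mathcal A$ that is invertible as an operator has its inverse in $\mathcal A$.

Let $\mathcal O_E$ be the open set of $|z|<h/4$ for which $K^z$ is invertible. For $z\in\mathcal O_E$, define a formal series $G_z=G_z(E)$ by $(G_z)^z=(K^z)^{-1}$. It is locally constant in $z$ and holomorphic in $E$, and
$$KG_z=G_zK=1,\qquad\|\hat G_z(m)\|\le\|(K^z)^{-1}\|\,e^{-z\cdot m}.\tag{2.4}$$

The next proof uses the Ronkin function, as in the theory of amoebas [13].

**Proposition 2.4.** *For real $E\ne0$, the set $\mathcal O_E$ has finitely many components, and they are convex. They carry distinct labels $w\in\mathbb Z^2$ such that $(w(z)-w(z'))\cdot(z-z')\ge0$.*

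*Proof.* Let $d_q(\zeta)=\det_\nu(1-H_q(\zeta)/E)$ be the regularized determinant. It is holomorphic, and $\log|d_q|\le Cq$ for $|\operatorname{Re}\zeta|\le h/2$. Conjugation by the $w_m$ shows that it is $(2\pi i/q)\mathbb Z^2$-periodic.

Let $N_q(z)$ be the mean of $q^{-1}\log|d_q(z+i\phi)|$ over $\phi$. This function is convex and bounded above. By Lemma 2.2, if $z\in\mathcal O_E$ and $q$ is large, then $d_q$ has no zero with real part near $z$. So $N_q$ is affine near $z$, and its gradient $w_q(z)\in\mathbb Z^2$ is a pair of winding numbers.

At one fixed point $z_0\in\mathcal O_E$, the eigenvalues of $H_q/E$ stay away from $1$. Weyl's inequality then gives $N_q(z_0)\ge-C$. By convexity, the $N_q$ are uniformly Lipschitz on $|z|<h/4$. Let $w(z)$ be the limit of $w_q(z)$ along a fixed free ultrafilter. This function is locally constant, takes finitely many values, and satisfies the stated inequality.

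It remains to show that its level sets are convex. Suppose that $w_q(z)=w_q(z')$. Then $N_q$ is affine near the segment $[z,z']$. Its Laplacian is the average of the positive measure $q^{-1}\Delta\log|d_q|$, so $d_q$ has no zero above this segment. By the three lines theorem, $\|(H_q(\zeta)-E)^{-1}\|$ is bounded above the segment by its maximum above the endpoints. Lemma 2.2 lets us pass to the limit. Thus $w(z)=w(z')$ implies $[z,z']\subset\mathcal O_E$. ∎

## 3. Towards limiting absorption: the weighted resolvents at a typical energy

Since the statements concern almost every $E$, we may fix $E_*>0$, set $I=\{|t|>E_*\}$, and assume $|E|>2E_*$.

### 3.1. The asymptotic velocity

Let $X=(X_1,X_2)$ be multiplication by $m$, and let $V=i[H,X]$. With $V_t=t^{-1}\int_0^te^{iuH}Ve^{-iuH}du$, we have $e^{itH}Xe^{-itH}=X+tV_t$. We write $\Pi_r=1(|H-E|\le r)$.

**Lemma 3.1.** *As $t\to\infty$, $V_t$ converges strongly to a pair $\bar V$ of elements of $\mathcal M$ that commute with $H$ and with each other. There is a countable dense set $\Sigma$ of unit vectors of $\mathbb R^2$ with the following property. For $\sigma\in\Sigma$, put $v=\sigma\cdot\bar V$ and $Y=\sigma\cdot V-v$. Then, for almost every $E$, as $r\to0$,*
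$$\tau(\Pi_r)=O(r),\qquad\|\Pi_rY\Pi_r\|_2^2=o(r),\qquad\lim_{\eta\to0}\limsup_{r\to0}\frac{\tau(\Pi_r1(|v|\le\eta))}r=0.\tag{3.1}$$

*Proof.* **Step 1: Existence of $\bar V$.** The mean ergodic theorem in $L^2(\tau)$ shows that $V_t1_I(H)$ converges in $\|\cdot\|_2$, hence strongly, for every $E_*$. On $\ker H$ the ordinary mean ergodic theorem applies. So $\bar V$ exists and commutes with $H$.

The two commuting self-adjoint operators $t^{-1}e^{itH}X_je^{-itH}$ converge to $\bar V_j$ on finitely supported vectors, hence in the strong resolvent sense. Therefore $\bar V_1$ and $\bar V_2$ commute.

**Step 2: The velocity does not vanish.** Let $\mathcal S_M$ be the set of $|E|>2E_*$ such that $\tau(\Pi_r)\le Mr$ for all $r<E_*$. By Lebesgue's differentiation theorem, almost every $E$ belongs to $\mathcal S=\bigcup_M\mathcal S_M$. This is the first claim of (3.1).

For every interval $J$, Lemma 2.3 gives $\|1_{\square_q}1_{J\cap\mathcal S_M}(H)\|^2\le16qM|J|$. By Kato's characterization of smooth operators [24, Theorem XIII.25],
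$$\int_{\mathbb R}\|1_{\square_q}e^{-iuqH}\psi\|^2du\le32\pi M\|\psi\|^2\qquad\text{for }\psi\in\operatorname{ran}1_{\mathcal S_M}(H).$$
Suppose also that $\bar V\psi=0$. For finitely supported $\psi'$,
$$\|(1-1_{\square_q})e^{-iuqH}\psi'\|\le\frac2q\sum_j\|X_j\psi'+uqV_{j,uq}\psi'\|,$$
and the limit of the right side is at most $C|u|\,\|\psi-\psi'\|$. So the integrand above tends to $\|\psi\|^2$ for every $u$. Fatou's lemma forces $\psi=0$.

Consequently the projections $1(\sigma\cdot\bar V=0)1_{\mathcal S}(H)$ are mutually orthogonal for non-parallel $\sigma$. All but countably many of them vanish. We choose $\Sigma$ among the directions for which they vanish for every rational $E_*$.

**Step 3: Differentiation.** The derivative of the measure $J\mapsto\tau(1_J(H)1(|v|\le\eta))$ decreases as $\eta\downarrow0$. By Step 2, its integral over $\mathcal S$ tends to $0$. This gives the third claim.

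The formula $J\times J'\mapsto\|1_J(H)Y1_{J'}(H)\|_2^2$ defines a finite measure on $I\times I$. It gives no mass to the diagonal, since the time average of $Y$ vanishes. Restrict it to $|t-t'|\le\eta$ and take the first marginal. For $2r\le\eta$, the mass that this marginal gives to $[E-r,E+r]$ bounds $\|\Pi_rY\Pi_r\|_2^2$. Its total mass decreases to $0$ with $\eta$, and so does its derivative almost everywhere. This gives the second claim. ∎

### 3.2. The real part of the weighted resolvents

**Proposition 3.2.** *For almost every $E$ and every $\sigma\in\Sigma$, there is a sequence $t\downarrow0$ along which $t\sigma\in\mathcal O_E$ and*
$$\operatorname{Re}\,(K^{t\sigma})^{-1}\to\operatorname{Re}G(E+i0),$$
*in the sense of matrix elements between basis vectors.*

*Proof.* Write $K_t=K^{t\sigma}=H-E+it\,\sigma\cdot V+O(t^2)$. We take $t=M/q$, with $M$ large and fixed.

**Step 1: $\|K_t^{-1}\|\le q$ for large $q$.** In this step the constants do not depend on $M$. If the claim fails, Lemma 2.2 gives, for infinitely many $q$, a unit vector $\psi$ supported in $\square_q$ with $\|K_t\psi\|\le C/q$.

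Then $\|(H-E)\psi\|\le CM/q$. With $\Pi=\Pi_{M^2/q}$, it follows that $\|(1-\Pi)\psi\|\le C/M$. Now
$$\Pi K_t\psi=(H-E+itv)\Pi\psi+it\,\Pi Y\Pi\psi+it\,\Pi(\sigma\cdot V)(1-\Pi)\psi+O(t^2).$$
By Lemma 2.3 and (3.1), $\|\Pi Y\Pi\psi\|\to0$. Hence $\|(H-E+itv)\Pi\psi\|\le C_1/q$ for large $q$.

Since $H$ and $v$ commute, the projection $\Pi'=\Pi_{4C_1/q}1(|v|\le4C_1/M)$ satisfies $\|\Pi'\psi\|\ge1/2$. Lemma 2.3 then gives $q\,\tau(\Pi')\ge1/64$. For large $M$ this contradicts the third claim of (3.1).

**Step 2: The limit.** The constants may now depend on $M$. For rational $\eta\in(0,1)$, let $v_\eta$ be equal to $(j+\frac12)\eta$ on the spectral subspace $j\eta\le v<(j+1)\eta$. Put $L_t=H-E+itv_\eta$.

On each of these finitely many subspaces, $L_t^{-1}$ is a resolvent of $H$. Cauchy transforms of measures have vertical boundary values almost everywhere. So, for almost every $E$, the matrix elements of $\operatorname{Re}L_t^{-1}$ tend to those of $\operatorname{Re}G(E+i0)$.

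Let $\phi,\phi'$ be basis vectors, and put $\psi=L_t^{-1}\phi$ and $\psi'=(K_t^*)^{-1}\phi'$. From $\tau(\Pi_r)=O(r)$ we get, for fixed $\Lambda\ge1$ and small $t$,
$$\|\psi\|\le\frac C{\sqrt{\eta t}},\qquad\|\psi'\|\le\frac C{\sqrt t},\qquad\|(1-\Pi_{\Lambda t})\psi\|+\|(1-\Pi_{\Lambda t})\psi'\|\le\frac C{\sqrt{\Lambda t}}.$$
For $\psi'$ we used that $K_t^{-1}=R_t+tR_tB_tR_t$, with $R_t=(H-E+it)^{-1}$ and $\|B_t\|\le C$. This follows from Step 1 and two applications of the resolvent identity. Moreover,
$$\|\Pi_{\Lambda t}Y\Pi_{\Lambda t}\psi\|\le\|\Pi_{\Lambda t}Y\Pi_{\Lambda t}\|_2\|L_t^{-1}\|=o(t^{-1/2}).$$
Since $K_t-L_t=itY+it(v-v_\eta)+O(t^2)$, we obtain
$$\limsup|\langle(L_t^{-1}-K_t^{-1})\phi,\phi'\rangle|=\limsup|\langle(K_t-L_t)\psi,\psi'\rangle|\le C(\Lambda\eta)^{-1/2}+C\eta^{1/2}.$$
Let $\Lambda\to\infty$, and then $\eta\to0$. ∎

### 3.3. The jumps of the weighted resolvents

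**Proposition 3.3.** *For almost every $E_0$ there is a finite, possibly empty, family of non-parallel primitive vectors $m_j\in\mathbb Z^2$ with the following properties. If $\sigma\cdot m_j\ne0$ for all $j$, then $t\sigma\in\mathcal O_{E_0}$ for small $t>0$. As germs in $E$ at $E_0$, the series $G_\sigma:=G_{t\sigma}$ have the form*
$$G_\sigma=G^0+\tfrac12\sum_j\operatorname{sgn}(\sigma\cdot m_j)\,\Delta_j.\tag{3.2}$$
*Moreover, $G^0(E_0)=\operatorname{Re}G(E_0+i0)$ and $\Delta_j(E_0)^*=-\Delta_j(E_0)$.*

*Proof.* If $0\in\mathcal O_{E_0}$, take the empty family. Otherwise, consider the components of $\mathcal O_{E_0}$ that have $0$ in their closure. Being open and convex, such a component contains $(0,1]z$ whenever it contains $z$. These components therefore generate finitely many disjoint open sectors.

By Propositions 2.4 and 3.2, the sectors cover $\Sigma$. So they are separated by finitely many rays. These rays come in opposite pairs, because $\mathcal O_{E_0}=-\mathcal O_{E_0}$.

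Suppose that two adjacent sectors have labels $w\neq w'$. Letting $z$ or $z'$ tend to $0$ in Proposition 2.4 shows that $(w-w')\cdot z$ is nonnegative on the first and nonpositive on the second. Their common ray is thus orthogonal to an integer vector. This defines the $m_j$.

Since $G_{-\sigma}(E_0)=G_\sigma(E_0)^*$, Proposition 3.2 gives $G_\sigma+G_{-\sigma}=2\operatorname{Re}G(E_0+i0)$ at $E_0$, for every sector. For each pair $z,z'\in\mathbb Q^2$, the holomorphic function $G_z+G_{-z}-G_{z'}-G_{-z'}$ of $E$ has countably many isolated zeros. We discard all of them. The germ $G^0=\frac12(G_\sigma+G_{-\sigma})$ is then independent of $\sigma$.

It follows that $G_\sigma$ has the same jump $\Delta_j$ across the two rays orthogonal to $m_j$, when $\sigma\cdot m_j$ passes from negative to positive values. This gives (3.2) and the last two identities. ∎

From now on $E_0$ is such an energy, and it is not an eigenvalue of $H$ on $\ell^2(\mathbb Z^2,\mathcal H)$. If one of the vectors is horizontal, we call it $m_0=(1,0)$. The others are numbered by $j\ge1$ and are given a positive second coordinate. For each $j$ we fix an oriented basis whose second vector is $m_j$, and we denote its coordinates by $(k_j,n_j)$.

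**Corollary 3.4.** *Uniformly for $E$ near $E_0$, the coefficients of $\Delta_j$ decay exponentially outside any given conic neighbourhood of $\mathbb Rm_j$. The coefficients*
$$\hat R(m)=\hat G^0(m)+\tfrac12\sum_j\operatorname{sgn}(n_j(m))\,\hat\Delta_j(m)$$
*decay exponentially in all directions.*

*Proof.* By (2.4), $\hat G_\sigma$ decays exponentially in a cone around any direction $e$ such that $\sigma\cdot e>0$. If $e$ is not parallel to $m_j$, one of the two rays orthogonal to $m_j$ has positive product with $e$. Writing $\Delta_j$ as the jump across this ray proves the first claim.

Near the direction $e$, compare $R$ with $G_\sigma$, where $\sigma\cdot e>0$. By (3.2), the difference is $\frac12\sum_j(\operatorname{sgn}n_j-\operatorname{sgn}\sigma\cdot m_j)\hat\Delta_j$. If $m_j$ is parallel to $e$, the two signs agree near $e$. The other terms decay by the first claim. We conclude by compactness of the set of directions. ∎

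## 4. Analysis of the absorbing case

### 4.1. An analytic space of slowly varying solutions

In a given basis, take small $y,g>0$ such that the four segments $(0,1](\pm y,\pm g)$ lie in $\mathcal O_{E_0}$. By Proposition 3.3,
$$\Delta:=G_{(y,g)}-G_{(y,-g)}=G_{(-y,g)}-G_{(-y,-g)}.\tag{4.1}$$
We use this in two cases.

- *Case $(j)$:* the basis attached to $m_j$, with $g\ll y$. Then $\Delta=\Delta_j$.
- *Physical case:* the physical basis, with $y\ll g$. Then $\Delta=\sum_{j\ge1}\Delta_j$.

In each case we may first fix the ratio of $y$ and $g$, as extreme as we like, and then take both numbers as small as we like.

Let $\mathcal B=e^{g|n|}\ell^2(\mathbb Z,\mathcal H)$ and $\mathcal B'=e^{-g|n|}\ell^2(\mathbb Z,\mathcal H)$. The commutator $[H(s),\chi]$ is compact from $\mathcal B$ to $\mathcal B'$. Let $(Tu)(n)=u(n+1)$.

**Proposition 4.1.** *For $E$ near $E_0$ and $s$ near $\mathbb T_y$, the operator $\Delta(E,s):\mathcal B'\to\mathcal B$ is holomorphic. Its range $\mathcal E(E,s)$ has constant finite dimension $d$ and consists of solutions of $K(s)u=0$. The operator $P=-\Delta[H,\chi]$ is a projection onto $\mathcal E$. There are a holomorphic frame $\Phi:\mathbb C^d\to\mathcal E$ and a holomorphic matrix $A$ such that*
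$$T\Phi(s)=\Phi(s+\delta)A(s),\qquad\|A_n(s)\|\le Ce^{g|n|},\tag{4.2}$$
*where $A_n(s)=A(s+(n-1)\delta)\cdots A(s)$ and $A_{-n}(s)=A_n(s-n\delta)^{-1}$.*

*Proof.* On each boundary circle of $\mathbb T_y$, the operator $K(s)$ has an inverse $G_+$ on $e^{-gn}\ell^2$ and an inverse $G_-$ on $e^{gn}\ell^2$. By (4.1), the difference $G_+-G_-$ has the same Fourier series on the two circles. It therefore extends holomorphically between them, and the extension is bounded by the maximum principle. The same is true with a slightly larger $y$. Clearly $K\Delta=\Delta K=0$.

Let $s$ lie on a boundary circle, and let $u\in\mathcal B$ solve $Ku=0$. Then $f=[H,\chi]u$ satisfies $f=K\chi u=-K(1-\chi)u$. Hence $G_-f=\chi u$ and $G_+f=-(1-\chi)u$, so that $Pu=u$.

In particular $P\Delta=\Delta$ on the circle, and so everywhere by analytic continuation. Thus $P$ is a compact projection onto $\mathcal E$, and its rank is finite and constant.

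Holomorphic vector bundles over an annulus are trivial, which gives $\Phi(E_0,\cdot)$. We set $\Phi(E,s)=P(E,s)\Phi(E_0,s)$. By covariance $T\mathcal E(s)=\mathcal E(s+\delta)$, and $\|T^n\|\le e^{g|n|}$ on $\mathcal B$. This gives (4.2). ∎

Note that $\mathcal E$ is the span of the columns of $\Delta$. In each of the two cases, it does not depend on the choice of $(y,g)$.

### 4.2. Flux and splitting

Let $s$ be real, and let $F_n$ be the flux form defined with $1_{[n,\infty)}$ in place of $\chi$. This form plays the same role in [16, 17]. For $u\in\mathcal E(E_0+i\varepsilon,s)$,
$$F_n(u,u)-F_{n+1}(u,u)=2\varepsilon\|u(n)\|^2.\tag{4.3}$$
At $E=E_0$ we have $\Delta^*=-\Delta$, and therefore
$$F(u,\Delta f)=i\langle Pu,f\rangle=i\langle u,f\rangle\qquad(u\in\mathcal E,\ f\in\mathcal B').\tag{4.4}$$
So $F$ is nondegenerate on $\mathcal E(E_0,s)$.

Define a covariant operator $D$ on $\ell^2(\mathbb Z,\mathbb C^d)$ by $(D(s)x)(n)=x(n+1)-A(s+n\delta)x(n)$.

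**Lemma 4.2.** *For $E=E_0+i\varepsilon$ and small $\varepsilon>0$, $D$ is invertible and $\|D^{-1}\|\le C/\varepsilon$.*

*Proof.* By compactness, there is $L$ such that
$$\sum_{|n|\le L}\|u(n)\|^2\ge c\|u\|_{\mathcal B}^2\qquad\text{on }\mathcal E.\tag{4.5}$$
Let $\tilde F_s$ be the quadratic form $\sum_{|n|\le L}F_n$, written in the frame $\Phi(s)$. By (4.3), $\tilde F_{s+\delta}(A(s)b)\le\tilde F_s(b)-c\varepsilon|b|^2$. Apply this at $s+n\delta$ with $b=x(n)$, and sum over $n$. We get $c\varepsilon\|x\|^2\le C\|Dx\|\,\|x\|$. Lemma 2.2 concludes the proof. ∎

For $u=\Phi(s)b$, put $x(n)=D^{-1}(s)_{n,-1}b$. This sequence decays exponentially. It follows the cocycle except for one jump, $x(0)-A(s-\delta)x(-1)=b$. Hence $u=P^+u+P^-u$, where $P^+u=\Phi(s)x(0)$ and $P^\pm u$ decays exponentially at $\pm\infty$.

This decomposition is unique since $D$ is injective. It defines a $T$-invariant splitting $\mathcal E=\mathcal E^+\oplus\mathcal E^-$. In the frame $\Phi$, the projection $P^+$ has matrix $\pi^+(s)=D^{-1}(s)_{0,-1}$. By (4.3), $\pm F\ge0$ on $\mathcal E^\pm$.

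Applying $K$ to the middle expression below shows that
$$G(E,s)[H,\chi]u=\chi P^+u-(1-\chi)P^-u=\big(\Phi(s+n\delta;0)\,D^{-1}(s)_{n,-1}\,b\big)_{n\in\mathbb Z}.\tag{4.6}$$

Put $\Delta^\pm=P^\pm\Delta$, so that $K\Delta^\pm=\Delta^\pm K=0$. Define a series $\Gamma$ by
$$\hat\Gamma=-1_{n\ge0}\,\hat\Delta^++1_{n<0}\,\hat\Delta^-=-\hat\Delta^++1_{n<0}\,\hat\Delta.\tag{4.7}$$
By (4.6), $\Gamma$ is the product of $D^{-1}$, a shift, and two multiplication operators that are holomorphic and uniformly bounded on $\mathbb T_y$. In particular $\Gamma\in\mathcal A$. In case $(j)$ we write $\Delta_j^\pm$ and $\Gamma_j$.

### 4.3. Decomposition of the resolvent

The following lemma is proved in Appendix A.

**Lemma 4.3.** *Assume (1.1) and $0<80dg\le y$. Let $A$ be a $d\times d$ matrix function, holomorphic on $\mathbb T_{2y}$, with $\|A_n\|\le C_0e^{gn}$ there for all $n\ge0$. If $\|D^{-1}\|\le C_0/\varepsilon$ and $\varepsilon$ is small, then*
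$$\sum_n\|\widehat{D^{-1}}(k,n)\|^2\le\varepsilon^{-C}e^{-y|k|/2}.$$
*The constant $C$ and the threshold on $\varepsilon$ depend only on $C_0,d,g,y,\delta$.*

In case $(j)$ the dimension $d$ does not depend on $(y,g)$. We may therefore choose $g/y$ so small that the lemma applies, with $y/2$ in place of $y$.

**Proposition 4.4.** *For $E=E_0+i\varepsilon$ and small $\varepsilon>0$,*
$$G(E)=R+\sum_j\Gamma_j=G^0+\tfrac12\sum_j\Delta_j-\sum_j\Delta_j^+,\qquad\|\hat\Gamma_j(m)\|\le\varepsilon^{-C}e^{-c|k_j(m)|-c\varepsilon|m|}.\tag{4.8}$$

*Proof.* The two expressions agree by (4.7). The first belongs to $\mathcal A$, and $K$ times the second equals $1$. So both are equal to $G(E)$.

Since $\|D^z-D\|\le C|z|$, Lemma 4.2 gives $\|\widehat{D^{-1}}(m)\|\le C\varepsilon^{-1}e^{-c\varepsilon|m|}$. Take the geometric mean of this bound and that of Lemma 4.3, and use the product form of $\Gamma_j$. ∎

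## 5. Limiting absorption principle

### 5.1. Convergence of the splitting in each direction

In a given basis, let $H_N$ be the compression of $H$ to $\{|k|\le N\}$. Up to a gauge transformation, it is periodic in $n$. The following lemma is proved in Appendix B.

**Lemma 5.1.** *For almost every $E_0$, the following holds in every basis and for every integer $C_1\ge1$. Let $\varepsilon=2^{-l}$ with $l$ large, let $N=C_1l$, and let $\varepsilon'\in[\varepsilon/2,\varepsilon]$. Then $\mathcal G(\varepsilon')=\langle n\rangle^{-2}(H_N-E_0-i\varepsilon')^{-1}\langle n\rangle^{-2}$ satisfies*
$$\|\mathcal G(\varepsilon')\|\le\varepsilon^{-1/2},\qquad\|\mathcal G(\varepsilon)-\mathcal G(\varepsilon')\|\le\varepsilon^{1/20}.$$

We assume from now on that $E_0$ has this property.

**Proposition 5.2.** *The coefficients of $\Delta_j^\pm(E_0+i\varepsilon)$ converge in norm as $\varepsilon\downarrow0$, and the limits are skew-adjoint series. Moreover, for every $\kappa>0$ there is $y'\in(0,\kappa)$ such that, uniformly for small $\varepsilon$,*
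$$\|\hat\Delta_j^\pm(m)\|\le Ce^{-y'(|k_j|-\kappa|n_j|)}.\tag{5.1}$$

*Proof.* **Step 1: Convergence for real phases.** We work in case $(j)$, with $\varepsilon,\varepsilon'$ as in Lemma 5.1. Fix $b\in\mathbb C^d$. At $E=E_0+i\varepsilon'$, put $f_{\varepsilon'}=[H,\chi]\Phi b$ and $\psi_{\varepsilon'}=G(E)f_{\varepsilon'}$. We view these functions of $(s,n)$ as vectors of $\ell^2(\mathbb Z^2,\mathcal H)$.

By (4.6) and Lemma 4.3, $\|1_{|k|>N}\psi_{\varepsilon'}\|\le\varepsilon^3$ if $C_1$ is large. Hence
$$\psi_{\varepsilon'}=(H_N-E)^{-1}1_{|k|\le N}f_{\varepsilon'}+O(\varepsilon^2).$$
The vector $\langle n\rangle^2f_{\varepsilon'}$ is bounded and Lipschitz in $\varepsilon'$. Lemma 5.1 therefore gives $\|\langle n\rangle^{-2}(\psi_\varepsilon-\psi_{\varepsilon'})\|\le C\varepsilon^{1/20}$.

By (4.6), $\Phi\pi^+b=\psi+(1-\chi)\Phi b$. Together with (4.5), this yields
$$\|\pi^+_\varepsilon-\pi^+_{\varepsilon'}\|_{L^2(\mathbb T)}\le C\varepsilon^{1/20}.$$

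**Step 2: Convergence in a strip.** By Lemma 4.3, the $k$-th Fourier coefficient of this difference is also at most $\varepsilon^{-C}e^{-c|k|}$. A weighted geometric mean of the two bounds is $C\varepsilon^{c'}e^{-c'|k|}$ with $c'>0$. Summing over dyadic $\varepsilon$, we see that $\pi^+_\varepsilon$ converges uniformly on a fixed strip. So the coefficients of $\Delta_j^\pm$ converge.

Now apply Proposition 4.1 with a smaller pair $(y',g')$, where $g'\le\kappa y'$. The space $\mathcal E$ and its splitting do not change. Hence $\Delta_j^\pm$ is uniformly bounded on $\mathbb T_{y'}$ between the corresponding weighted spaces. This gives (5.1).

**Step 3: Skew-adjointness.** Let $Y_j$ be the real part of the limit of $\Delta_j^+$. Pass to the limit in (4.8) and take real parts. Since $G^0(E_0)=\operatorname{Re}G(E_0+i0)$, we get $\sum_jY_j=0$.

By (5.1), $Y_j$ decays exponentially outside any conic neighbourhood of $\mathbb Rm_j$. Near this line it is equal to minus the sum of the other terms, which decay there. So $Y_j\in\mathcal A$. Also $KY_j=0$. As $E_0$ is not an eigenvalue of $H$, we conclude that $Y_j=0$. ∎

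### 5.2. Construction of the modes

We now turn to the physical case.

**Proposition 5.3.** *As $\varepsilon\downarrow0$, the projections $P^\pm$ converge uniformly on a strip. In the limit, $\mathcal E^+$ and $\mathcal E^-$ are orthogonal for $F$, and $\pm F$ is positive definite on $\mathcal E^\pm$.*

*Proof.* Let $\varepsilon>0$ be small and $j\ge1$. The coefficients of $\Delta_j^+$ decay exponentially on $\{n_j\ge0\}$, since $\Gamma_j\in\mathcal A$. They also decay away from $\mathbb Rm_j$, by (5.1). Hence they decay on the half-plane $\{n\ge0\}$. Likewise, those of $\Delta_j^-$ decay on $\{n<0\}$. So the series
$$\Delta^+-\sum_{j\ge1}\Delta_j^+=-\Big(\Delta^--\sum_{j\ge1}\Delta_j^-\Big)$$
belongs to $\mathcal A$. It is annihilated by the invertible element $K$, and therefore vanishes.

Choose a cone $|k|\le C|n|$ that contains all the $m_j$, $j\ge1$, in its interior. By (5.1), $\hat\Delta^\pm$ decays exponentially outside this cone, and it grows at an arbitrarily small exponential rate inside it. For small $y''>0$ we obtain, uniformly for small $\varepsilon$,
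$$\|\hat\Delta^\pm(k,n)\|\le Ce^{-2y''|k|+g|n|/2}.$$
By dominated convergence, $\Delta^\pm$ and $P^\pm=-\Delta^\pm[H,\chi]$ converge uniformly on $\mathbb T_{y''}$.

In the limit, $\Delta^-$ is skew-adjoint by Proposition 5.2. As in (4.4), $F(u,\Delta^-f)=i\langle P^-u,f\rangle$, and this vanishes for $u\in\mathcal E^+$. So the splitting is orthogonal. The form $F$ is nondegenerate, and it is semidefinite on each summand. It is therefore definite on each. ∎

The limits $\mathcal E^\pm(s)$ are analytic complex vector bundles over $\mathbb T$, so they have analytic frames. The Gram–Schmidt process gives analytic frames $\varphi^\pm(s)$ that are orthonormal for $\pm F$. By (4.3) with $\varepsilon=0$, we have $T\varphi^\pm(s)=\varphi^\pm(s+\delta)U^\pm(s)$ with $U^\pm$ unitary. This proves the first part of Theorem 2.1.

By (4.4), the limits of $\Delta^\pm$ are
$$\Delta^\pm=\mp i\,\varphi^\pm(\varphi^\pm)^*.\tag{5.2}$$
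Finally, $A(E_0+i\varepsilon)=A(E_0)+O(\varepsilon)$, and $A(E_0)$ is conjugate to a unitary cocycle. Hence, for real $s$,
$$\|\Delta^\pm(E_0+i\varepsilon,s)_{n,n'}\|\le Ce^{C\varepsilon|n-n'|}.\tag{5.3}$$

### 5.3. The evanescent part

Let $Z_\varepsilon=G-\Gamma$ at $E=E_0+i\varepsilon$, where $\Gamma$ is given by (4.7) in the physical case.

**Proposition 5.4.** *Fix $s\in\mathbb T$. For almost every $E_0$, the entries of $Z_\varepsilon(s)$ converge in norm. Uniformly for small $\varepsilon$,*
$$\|Z_\varepsilon(s)_{n,n'}\|\le Ce^{C\sqrt{|n'|}-\gamma|n-n'|},$$
*where $\gamma>0$ does not depend on $s$.*

*Proof.* **Step 1: Decay with a polynomial loss.** By (4.7) and (4.8),
$$\hat Z_\varepsilon=\hat R+\hat\Gamma_0+\sum_{j\ge1}(1_{n_j<0}-1_{n<0})\hat\Delta_j.$$
The factor in the sum vanishes near $\mathbb Rm_j$, and $|k_0|=|n|$. Corollary 3.4 and (4.8) give, after summation over $k$,
$$\|Z_\varepsilon(s)_{n,n'}\|\le\varepsilon^{-C}e^{-c|n-n'|}.\tag{5.4}$$

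**Step 2: A local bound.** The measures $\mathfrak m_n(J)=\operatorname{tr}1_J(H(s))_{n,n}$ have uniformly bounded mass on $I$, by (2.2). For $\varepsilon'\in[\varepsilon/2,\varepsilon]$,
$$\|G(E_0+i\varepsilon',s)_{n,n'}\|\le C+C\int_I\frac{d(\mathfrak m_n+\mathfrak m_{n'})(t)}{|t-E_0|+\varepsilon}.$$
The integral of the right side over a bounded set of energies $E_0$ is $O(\log\frac1\varepsilon)$. By the Chebyshev inequality and the Borel–Cantelli lemma, almost every $E_0$ satisfies, for all small dyadic $\varepsilon$,
$$\|G(E_0+i\varepsilon',s)_{n,n'}\|\le\varepsilon^{-1/4}\qquad\text{for }|n|,|n'|\le\log^2\varepsilon.\tag{5.5}$$

**Step 3: Comparison of two values of the absorption.** Put
$$Z^+=G+\Delta^+=Z+1_{n<n'}\Delta,\qquad Z^-=G-\Delta^-=Z-1_{n\ge n'}\Delta.$$
By (5.3) and (5.4), $Z^\pm$ is bounded on $e^{\mp cn/2}\ell^2$, where it is the inverse of $K(s)$. The resolvent identity gives
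$$Z_\varepsilon^\pm-Z^\pm_{\varepsilon'}=i(\varepsilon-\varepsilon')Z_\varepsilon^\pm Z_{\varepsilon'}^\pm.$$

Consider an entry with $|n|,|n'|\le\frac12\log^2\varepsilon$. In the matrix product, each intermediate index $|l|\le\log^2\varepsilon$ contributes at most $C\varepsilon^{-1/2}$, by (5.3) and (5.5). The other indices contribute $O(1)$ in total, by (5.3) and (5.4). So this entry of $Z_\varepsilon-Z_{\varepsilon'}$ is $O(\varepsilon^{1/3})$. By dyadic summation, the same holds for all $\varepsilon'\le\varepsilon$. This proves the convergence.

Given $n,n'$, choose a dyadic $\varepsilon$ such that $\log\frac1\varepsilon$ is within $1$ of $C+c'|n-n'|+2\sqrt{|n|+|n'|}$. Use (5.4) for $\varepsilon'\ge\varepsilon$ and the comparison for $\varepsilon'<\varepsilon$. In both cases,
$$\|Z_{\varepsilon'}(s)_{n,n'}\|\le\varepsilon^{-C}e^{-c|n-n'|}+C\varepsilon^{1/3}.$$
For small $c'$ this is the required bound. ∎

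*End of the proof of Theorem 2.1.* The convergence of $G$, the uniform bound and (2.3) follow from (5.2), (5.3) and Proposition 5.4.

In the limit, $Z^\pm K=1$. Each row of $Z^-$ is bounded and decays exponentially at $+\infty$. Each row of $Z^+$ is bounded and decays exponentially at $-\infty$. If $u$ is a subexponential solution, it follows that
$$\chi u=Z^-[H,\chi]u,\qquad(1-\chi)u=-Z^+[H,\chi]u.$$
Hence $u=-\Delta[H,\chi]u\in\mathcal E$.

By (2.3), the columns of $G(E_0+i0)-G(E_0+i0)^*-i\sum_\pm\varphi^\pm(\varphi^\pm)^*$ are decaying solutions. They vanish unless $E_0$ is one of the countably many eigenvalues of $H(s)$. So the density of the matrix spectral measure of $H(s)$ has rank $r_++r_-$. Almost everywhere, this rank is the multiplicity. ∎

*Proof of Corollary 1.2.* Condition (5.5) defines a Borel set of pairs $(E_0,s)$. By Fubini's theorem, for almost every $E_0$ it holds for almost every $s$. Then $\mathcal E(E_0,s)$ is the space of all subexponential solutions, which is the Oseledets space of exponent zero. The frame $(\varphi^+,\varphi^-)$ provides the conjugacy. ∎

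### 5.4. Return to the waveguide and definition of the physical solution

*Proof of Theorem 1.1.* **Step 1: The operator $H$.** Identify $L^2(\Omega)$ with $\ell^2(\mathbb Z,L^2(\mathcal C_0))$, and put
$$\mathcal L_s=-\operatorname{div}\mu_s\nabla+\rho_s,\qquad H(s)=-\rho_s^{1/2}\mathcal L_s^{-1}\rho_s^{1/2},\qquad E=-\frac1{1+\omega^2}.$$
The family $H(s)$ is covariant and self-adjoint. The form of $\mathcal L_s$ remains coercive for $s$ in a small strip, and after conjugation by small exponential weights in $x$.

So the blocks of $\mathcal L_s^{-1}$ from $L^2(\mathcal C_0)$ to $H^1(\mathcal C_n)$ are holomorphic in $s$ and decay exponentially in $n$. The embedding $H^1(\mathcal C_0)\subset L^2(\mathcal C_0)$ belongs to $\mathfrak S_\nu$ for $\nu>\dim\Omega$. Thus (2.2) holds. By the same coercivity, a subexponential function $u$ solves (1.2) if and only if $\varphi=\rho_s^{1/2}u$ solves $H(s)\varphi=E\varphi$.

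**Step 2: The modes.** For such a solution, $F(\varphi,\varphi)$ does not change if $\chi$ is replaced by $\theta(x)=\min(\max(x,0),1)$. Put $f_\theta=(\mathcal L_s-(1+\omega^2)\rho_s)(\theta u)$, which has bounded support. Then $[H,\theta]\varphi=-E\rho_s^{1/2}\mathcal L_s^{-1}f_\theta$, and
$$F(\varphi,\varphi)=iE^2\langle f_\theta,u\rangle=2E^2Q(u).$$
We set $u^\pm=\sqrt2\,|E|\,\rho_s^{-1/2}\varphi^\pm$. These functions are analytic in $s$ with values in $H^1(\mathcal C_0)$, because $u=(1+\omega^2)\mathcal L_s^{-1}\rho_su$.

Complex conjugation preserves the space of subexponential solutions and changes the sign of $Q$. Hence $r_+=r_-$. Theorem 2.1 now gives (i) and (ii).

**Step 3: Existence of the limit.** We use the following classical theorem [26, §6.1]. If $\mathbb A$ is self-adjoint and $B$ is Hilbert–Schmidt, then $B(\mathbb A-t-i\varepsilon)^{-1}B^*$ converges in norm for almost every real $t$.

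Take for $\mathbb A$ the perturbed operator, and let $B=1_{|x|\le L}1_J(\mathbb A)$ with $J$ a bounded interval. The block estimates of Step 1 also hold for the perturbed coefficients, so $B$ is Hilbert–Schmidt. Thus, for almost every $\omega$ and every $f$, $u_\varepsilon$ converges in $L^2_{loc}$. By Caccioppoli's inequality it converges in $H^1_{loc}$, to a solution $u$ of $(\mathscr P_0)$.

**Step 4: The radiation condition.** Let $\theta_0(x)$ be a smooth function that vanishes on the perturbation and on the support of $f$, and equals $1$ for large $|x|$. Then $\theta_0u_\varepsilon$ solves the unperturbed equation with a source $f_\varepsilon$. This source has a fixed bounded support and converges in the dual of the form domain. With $E_\varepsilon=-(1+\omega^2+i\varepsilon)^{-1}$,
$$\rho_s^{1/2}\theta_0u_\varepsilon=G(E_\varepsilon,s)\,w_\varepsilon,\qquad w_\varepsilon=-E_\varepsilon\,\rho_s^{1/2}\mathcal L_s^{-1}f_\varepsilon,$$
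and $w_\varepsilon$ converges in a space of exponentially decaying sequences.

We have $E_\varepsilon=E+iE^2\varepsilon+O(\varepsilon^2)$. For an exponentially decaying $w$, the quantity $\operatorname{Im}\langle G(E+iE^2\varepsilon)w,w\rangle$ is bounded by Theorem 2.1. Hence $\|G(E+iE^2\varepsilon)w\|=O(\varepsilon^{-1/2})$. By the resolvent identity, replacing $E_\varepsilon$ by $E+iE^2\varepsilon$ changes the result in each cell by $O(\varepsilon)$.

Therefore $\rho_s^{1/2}\theta_0u=G(E+i0,s)w_0$. Now (2.3) gives (1.3) in $L^2(\mathcal C_n)$, after decreasing $\gamma$. Caccioppoli's inequality gives it in $H^1(\mathcal C_n)$.

**Step 5: Uniqueness.** Suppose that $u$ satisfies (1.3) and solves $(\mathscr P_0)$ with $f=0$. Conservation of the flux gives $|a^+|^2=-|a^-|^2$, so $a^\pm=0$. Then $u\in H^1(\Omega)$. It vanishes unless $\omega^2$ is one of the countably many eigenvalues of the perturbed operator. ∎

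## 6. Conclusions and extensions

At almost every frequency, an analytic quasiperiodic waveguide of order 2 has finitely many propagative modes and a radiation condition that makes the Helmholtz problem well posed. No separation between the propagative and the localized channels has to be assumed.

Three questions are left open.

- The theorem says nothing about the exceptional null set of frequencies, which carries the singular spectrum.
- The analytic space $\mathcal E$ of Proposition 4.1 exists for every irrational $\delta$. We proved the convergence of its splitting only under (1.1).
- Lemma 2.3 and Proposition 2.4 are specific to two periods, and the method does not cover quasiperiodic coefficients of higher order.

## Appendix A. Proof of Lemma 4.3

The proof draws on two earlier ideas. One is Jitomirskaya's observation that a determinant cannot be small along a long piece of orbit [20]. The other is the use of Cramer's rule for long-range operators by Bourgain and Jitomirskaya [7].

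After the change of basis $(k,n)\mapsto(-n,k)$, the series $D$ is realized on $\ell^2(\mathbb Z,\mathbb C^d)$ by
$$B(w)=w\Lambda-\hat A,\qquad\Lambda=\operatorname{diag}(e^{2\pi ik\delta}),\qquad|w|=1,$$
where $\hat A$ is convolution by the Fourier coefficients of $A$. By Parseval's identity, it suffices to prove that $\|B(w)^{-1}_{k,0}\|\le\varepsilon^{-C}e^{-y|k|/4}$. For $|k|\le C\log\frac1\varepsilon$, this follows from $\|B(w)^{-1}\|\le C_0/\varepsilon$.

Write $B^{t}=e^{tk}Be^{-tk}$. For a finite set $J\subset\mathbb Z\times\{1,\dots,d\}$, let $\operatorname{vol}_J(B)$ be the norm of the exterior product of the columns of $B$ indexed by $J$. It is submultiplicative over disjoint unions. An *interval of length $N$* consists of all the indices at $N$ consecutive sites.

**Step 1: Upper bound.** We claim that for $t\in\{0,\pm y\}$, $|w|=1$ and every interval $J$ of length $N$,
$$\operatorname{vol}_J(B^t(w))\le Ce^{3gdN}.\tag{A.1}$$
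The exterior product is a polynomial in $w$. By the maximum principle, it suffices to prove the bound for $|w|=e^{2g}$. On this circle, $\operatorname{vol}_J(B^t)=e^{2gdN}\operatorname{vol}_J(M)$, where $M=1-\mathcal T/w$ and $\mathcal T=\Lambda^{-1}\hat A^t$.

The hypothesis on $A_n$ gives $\|\mathcal T^n\|\le C_0e^{gn}$. So $M^{\pm1}$ are uniformly bounded, and $\log M=-\sum_{n\ge1}(\mathcal T/w)^n/n$ converges. The trace $\tau$ averages over $\arg w$, so $\tau(\log M)=0$. The Fuglede–Kadison formula [14] then gives $\tau(\log M^*M)=2\operatorname{Re}\tau(\log M)=0$.

Approximating the logarithm by polynomials on a compact subset of $(0,\infty)$, we find
$$2\log\operatorname{vol}_J(M)=\operatorname{tr}\log(1_JM^*M1_J)=\operatorname{tr}(1_J\log M^*M)+o(N).$$
The last trace is a Birkhoff sum of a continuous function of $\arg w$ with mean zero. It is $o(N)$ by unique ergodicity. The estimates are uniform in $A$ by Montel's theorem. This proves (A.1).

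**Step 2: Lower bound.** We claim that for $N\ge C\log\frac1\varepsilon$ and $|w_0|=1$,
$$\operatorname{vol}_J(B(w_0))\ge e^{-6gdN}.\tag{A.2}$$
By covariance we may take $J=[0,N)$. Let $v_0$ denote the left side. Since $B(w)=(1+(w-w_0)\Lambda B(w_0)^{-1})B(w_0)$, we have $\operatorname{vol}_J(B(w))\le2v_0$ for $|w-w_0|\le e^{-gN}$.

Let $\mathcal K$ be the union of the arcs of length $e^{-gN}$ centred at the points $w_0e^{-2\pi il\delta}$, $0\le l<N$. On the $l$-th arc, $\operatorname{vol}_{[l,l+N)}(B)\le2v_0$ by covariance. With (A.1), we get $\operatorname{vol}_{[0,2N)}(B)\le Cv_0e^{3gdN}$ on $\mathcal K$.

The principal minor of $B(w)$ on $[0,2N)$ is bounded by this volume. It is a polynomial of degree $2dN$ whose leading coefficient has modulus $1$. Its maximum on $\mathcal K$ is therefore at least $\operatorname{cap}(\mathcal K)^{2dN}$, where $\operatorname{cap}$ is the logarithmic capacity.

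By (1.1), the centres of the arcs are $e^{-o(N)}$ apart. By a theorem of Hardy and Littlewood [18] (see also [9]), (1.1) also implies $\sum_{l=1}^n\log|1-e^{2\pi il\delta}|\ge-o(n)$. The logarithmic energy of the normalized arc length on $\mathcal K$ is thus
$$g-\frac2{N^2}\sum_{n<N}\sum_{l=1}^n\log|1-e^{2\pi il\delta}|+o(1)\le g+o(1).$$
So $\operatorname{cap}(\mathcal K)\ge e^{-g-o(1)}$, and $v_0\ge e^{-5gdN-o(N)}$. This proves (A.2).

**Step 3: A large minor.** Let $N=|k|\ge C\log\frac1\varepsilon$. Let $J$ be an interval of length $N$ centred at $k$, and let $J'$ be its $\eta N$-neighbourhood. We choose $\eta<1/4$ so small that $J'$ has at most $e^{gdN}$ subsets of cardinality $dN$.

The block $B_{(J')^c,J}$ has norm at most $Ce^{-y\eta N}$, which is much smaller than $\varepsilon/N$. Since $\|B^{-1}\|\le C_0/\varepsilon$, deleting these rows divides $\operatorname{vol}_J(B)$ by at most $2$. By (A.2) and the Cauchy–Binet formula, there is a set of rows $\mathcal I\subset J'$ such that
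$$|\det B_{\mathcal I,J}|\ge e^{-7gdN}.$$

**Step 4: Cramer's rule.** Let $[\mathcal I]$ denote the sum of the sites of the indices in $\mathcal I$. For every set $\tilde J$ of $dN$ indices,
$$\det B^t_{\mathcal I,\tilde J}=e^{t([\mathcal I]-[\tilde J])}\det B_{\mathcal I,\tilde J}.$$
Suppose that $\tilde J$ differs from $J$ by at most one index. Then (A.1) with $t=\pm y$ gives
$$|\det B_{\mathcal I,\tilde J}|\le Ce^{3gdN-y|[\mathcal I]-[\tilde J]|}.$$
Taking $\tilde J=J$ shows that $y|[\mathcal I]-[J]|\le10gdN+C$. If $\tilde J$ is obtained by replacing an index at the site $k$ by an index at a site $l$ outside $J$, it follows that
$$|\det B_{\mathcal I,\tilde J}|\le Ce^{13gdN-y|l-k|}.$$

Let $x$ be a column of $B^{-1}$ at the site $0$. Since this site is not in $J'$, we have $B_{\mathcal I,J}x_J=-B_{\mathcal I,J^c}x_{J^c}$. Cramer's rule and $80dg\le y$ give
$$|x(k)|\le Ce^{20gdN}\sum_{l\notin J}e^{-y|l-k|}|x(l)|\le C\varepsilon^{-1}e^{-y|k|/4}.\qquad∎$$

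## Appendix B. Proof of Lemma 5.1

Changing the sign of $H$ and taking adjoints if necessary, we may assume that $E_0$ ranges over a bounded subset of $(2E_*,\infty)$. The symbol $\lesssim$ hides constants and powers of $\log\frac1\varepsilon$, hence also powers of $N$.

A Fourier transform in $n$ decomposes $H_N$ into compact self-adjoint operators $\mathsf h(\xi)$, $\xi\in\mathbb T$. Their first two derivatives are uniformly bounded, and $\operatorname{tr}|\mathsf h|^\nu\le CN$. A vector $\langle n\rangle^{-2}\psi$ with $\|\psi\|\le1$ becomes a function $f(\xi)$ of bounded $C^1$ norm. All the majorants below are uniform over such functions and over $\varepsilon'$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the positive eigenvalues of $\mathsf h(\xi)$, completed by zeros. There is $l_0=O(N)$ such that $\lambda_{l_0+1}\le E_*$. Put $\mathsf p(t)=(|t-E_0|+\varepsilon)^{-1}$, so that $\int\mathsf p(t)\,dE_0\lesssim1$. Then
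$$\|\mathcal G(\varepsilon')\|\le C+C\sum_{l\le l_0}\int\mathsf p(\lambda_l)\,d\xi.$$
So the first inequality of the lemma fails only on a set of measure $\lesssim\varepsilon^{1/2}$.

**Step 1: Regularity of the bands.** The sum $\Theta_l=\lambda_1+\dots+\lambda_l$ is the supremum of $\operatorname{tr}(\mathsf P\mathsf h)$ over orthogonal projections $\mathsf P$ of rank at most $l$ (Ky Fan's principle [8]). Hence $\Theta_l''+Cl$ is a positive measure of mass $Cl$. In particular, $\lambda_l'$ has total variation $\lesssim1$ for $l\le l_0+1$.

Let $g_l=\lambda_l-\lambda_{l+1}$. Where $g_l>0$, let $\mathsf P_l$ be the spectral projection on the first $l$ eigenvalues. Second order perturbation theory gives
$$\Theta_l''=\operatorname{tr}(\mathsf P_l\mathsf h'')+\operatorname{tr}(\mathsf P_l'\mathsf h')\ge-Cl+g_l\|\mathsf P_l'\|_{HS}^2.$$
With $\beta=\varepsilon^{3/2}$, we deduce that
$$\int g_l\|\mathsf P_l'\|^2\,d\xi\lesssim1,\qquad\int_{g_l<\beta}|g_l'|^2\,d\xi=-\int\min(g_l,\beta)\,dg_l'\lesssim\beta.$$
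Let $\theta$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Then $a_l=\theta(g_l/\beta)\mathsf P_l$ satisfies $\int\|a_l'\|^2\lesssim1/\beta$, and so $\int\|a_l'\|\lesssim\varepsilon^{-3/4}$.

**Step 2: Summation by parts.** Let
$$\Psi(t)=\log\frac{t-E_0-i\varepsilon}{t-E_0-i\varepsilon'}.$$
We have $|\Psi|\le C\varepsilon\mathsf p$, $|\Psi'|\le C\varepsilon\mathsf p^2$ and $|\Psi''|\le C\mathsf p/\varepsilon$. We must estimate $\int\langle\Psi'(\mathsf h)f,\tilde f\rangle\,d\xi$, where
$$\Psi'(\mathsf h)=\sum_{l\le l_0}\big(\Psi'(\lambda_l)-\Psi'(\lambda_{l+1})\big)\mathsf P_l+O(\varepsilon).$$
Replacing $\mathsf P_l$ by $a_l$ costs at most $C\varepsilon^{1/2}\sum_l\int\mathsf p(\lambda_l)\,d\xi$. The integral of this quantity in $E_0$ is $\lesssim\varepsilon^{1/2}$. There remain $2l_0$ terms of the form
$$\int\Psi'(\lambda)\,\langle a_lf,\tilde f\rangle\,d\xi,\qquad\lambda\in\{\lambda_l,\lambda_{l+1}\}.$$

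**Step 3: Integration by parts.** Let $\eta=\varepsilon^{1/20}$, and split each term with the cutoff $\theta(|\lambda'|/\eta)$.

In the part containing the cutoff, write $\Psi'(\lambda)=(\Psi(\lambda))'/\lambda'$ and integrate by parts. This part is bounded by $C\varepsilon\int\mathsf p(\lambda)\,d\mathfrak m$, where $\mathfrak m$ is a positive measure of mass $\lesssim\eta^{-2}\varepsilon^{-3/4}$ that does not depend on $E_0,f,\tilde f$. The integral of this bound in $E_0$ is $\lesssim\varepsilon^{3/20}$.

The other part is supported in $\Xi=\{|\lambda'|<\eta\}$. Divide $\mathbb T$ into $\lesssim1/\eta$ intervals, inside each of which $\lambda'$ oscillates by at most $\eta$. On those that meet $\Xi$ we have $|\lambda'|\le2\eta$, so their images have total length at most $2\eta$. Hence the $\eta^2$-neighbourhood of $\lambda(\Xi)$ has measure $\lesssim\eta$. For $E_0$ outside this neighbourhood, this part is at most $C\varepsilon\eta^{-4}=C\varepsilon^{4/5}$.

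By Chebyshev's inequality, the second inequality of the lemma fails only on a set of measure $\lesssim\varepsilon^{1/20}$. These measures are summable over dyadic $\varepsilon$. There are countably many bases and integers $C_1$, so the Borel–Cantelli lemma concludes the proof. ∎
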